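\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\p}{\partial}
\newcommand{\R}{{\mathbb R}}
\newcommand{\B}{{\mathbb B}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\e}{\varepsilon}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bb}{{\mathbf b}}
\newcommand{\bx}{\boxtimes}
\newcommand{\adv}[1]{\langle #1\cdot\nabla\rangle}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
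\DeclareMathOperator{\supp}{supp}

\title{Internal stabilization without feedback and control of the
solution operator for Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the 2D and 3D Navier--Stokes equations with the no-slip
condition and a control supported by an arbitrary open set. We prove
that every continuous map from a compact subset of the energy space
into that space is uniformly approximated, in any prescribed time, by
the solution operator of a single open-loop control. In particular, a
non-stationary solution can be stabilized at any rate without observing
the state, outside a set of times of arbitrarily small measure. This
holds for all initial data in 2D and for arbitrarily large $H^1$ balls
in 3D. The proof rests on a description of the Lie algebra generated by
linearized Euler operators and on the streaming produced by oscillating
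boundary layers.
\end{abstract}

\section{Introduction}
Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a bounded connected domain
with a $C^\infty$ boundary~$\Gamma$, and let $\omega\subset\Omega$ be a
non-empty open set. This paper deals with the system
\begin{align}
\p_tu+\adv{u}u-\nu\Delta u+\nabla p&=h+\zeta,\quad \diver u=0,\label{ns}\\
u|_\Gamma&=0,\label{bc}
\end{align}
in which $\nu>0$ and the force~$h$ are given, and the control~$\zeta$ is
supported in~$\omega$. The phase space~$H$ consists of the
square-integrable divergence-free fields tangent to~$\Gamma$.

Local exact controllability to trajectories for~\eqref{ns}, \eqref{bc}
was proved in~\cite{Ima,FGIP}. The global problem was posed by
J.-L.~Lions~\cite{Lions}. Coron's return method settles it on closed
surfaces~\cite{CF} and for the Navier slip condition~\cite{Cor,CMS}.
For no-slip walls, \cite{CMSZ} treats a rectangle with the help of a
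small distributed force. Local feedback stabilization of stationary
flows was obtained in~\cite{BT,Fur}, among other works. Barbu, Rodrigues,
and Shirikyan~\cite{BRS} extended it to non-stationary solutions. Their
result has since been adapted to other settings (see~\cite{PR} and the
references there), and stabilization of the linearized equation has
become a tool for proving mixing under localized noise~\cite{Shi,LXZ}.

In each of these results the control is computed from the state of the
fluid, either once, at the initial time, or continually, through a
feedback. The state of a turbulent flow is hardly ever known. We
therefore ask what can be done by \emph{one} control applied to
\emph{all} initial states. For a linear equation the answer is only a
translation, since the control cancels from the difference of two
solutions. For the Navier--Stokes system there turns out to be no
restriction at all. The following statement summarizes
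Theorem~\ref{T:main} and Corollary~\ref{C:stab}.

\medskip
\noindent{\sc Main Theorem.}
{\it Let $h\in L^\infty(\R_+,H)$, let $K\subset H$ be compact, and let $\e>0$.
\begin{itemize}
\item[\bf(a)] For any $T>0$ and any continuous map $\Phi:K\to H$ there is
$\zeta\in C_0^\infty((0,T)\times\omega)$ such that every Leray--Hopf
solution of~\eqref{ns}, \eqref{bc} with $u(0)\in K$ satisfies
$$
|u(T)-\Phi(u(0))|_{L^2}\le\e .
$$
\item[\bf(b)] Let $\hat u$ be a global strong solution with $\zeta=0$, and
let $\lambda>0$. There are a set $J\subset\R_+$ of measure at most~$\e$
and a smooth control~$\zeta$ supported in $J\times\omega$ such that every
Leray--Hopf solution with $u(0)\in K$ satisfies
\begin{equation}\label{decay}
|u(t)-\hat u(t)|_{L^2}\le\e\,e^{-\lambda t},\quad t\notin J.
\end{equation}
If $d=2$, then~\eqref{decay} holds for every $u(0)\in H$ as soon as~$t$
exceeds a time depending on~$|u(0)|_{L^2}$.
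\end{itemize}}

The set~$K$ may be any ball of $H\cap H_0^1$. Part~(a) shows that any
continuous transformation of~$K$ produced by a feedback law, even a
nonlinear one acting in the whole domain, is reproduced with arbitrary
accuracy by a localized open-loop force. When~$K$ is a single point,
(a)~is the approximate controllability asked for by Lions. The subject of
this paper is the passage from one state to the whole solution operator.
In dimension two we obtain an exact description of the closure of the set
of solution operators (Corollary~\ref{C:2D}).

Compared with~\cite{BRS}, part~(b) requires neither smallness of
$u(0)-\hat u(0)$ nor any measurement. In return, the velocity is far
from~$\hat u$ during the short pulses forming~$J$, and we give no bound
on the size of the control. Note also that $\e=0$ is impossible in~(a):
by backward uniqueness, one control cannot merge two strong solutions.

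Steering a family of states by one input has been studied for ordinary
differential equations~\cite{AS20} and for the bilinear Schr\"odinger
equation~\cite{CMSB}. Vibrational stabilization~\cite{Mee} and enhanced
dissipation of passive scalars~\cite{CKRZ} are related phenomena. In
those problems the control multiplies the state. Here it is additive and
localized, and we know of no published result of type~(a) or~(b)
for~\eqref{ns}, even in the absence of a boundary.

\smallskip
Here is the idea of the proof. As in the geometric approach
of~\cite{AS05,GHM}, we consider the closed semigroup of maps that can be
approximated in arbitrarily short time, but we require the control to be
the same for all states. If the fluid is moved along a field~$a$ with
speed~$1/\tau$ during a short time~$\tau$, then the initial state is
transformed by the Euler equation linearized at~$a$. Following
Coron~\cite{Cor}, we take~$a$ potential outside~$\omega$. Such a field
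violates~\eqref{bc}. We repair this by adding fast potential
oscillations, whose Stokes layers make the wall act as if it were sliding
with the velocity~$a/\tau$. This is Rayleigh's steady streaming,
see~\cite{Ray,Nyb,Ril,IM} for the formal theory. To keep the layers
stable we spread the oscillation over many lacunary frequencies.

The heart of the proof is to find what the linearized Euler flows
generate. Two vortices with disjoint supports interact only through the
pressure, so the commutator of their operators is a smoothing
operator~$C$. Three further commutators, with a triad of short waves two
of which have the same length, give in the weak limit a \emph{product}
$MC$ or~$CM$, where~$M$ is a first-order operator of the kind met in the
anisotropic kinetic alpha effect~\cite{FSS}. Such products yield
operators of rank one, and then all linear maps that preserve the angular
momenta associated with the symmetries of~$\Omega$. Friction at the wall
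removes this last constraint. Finally, the quadratic term of the equation
squares a coordinate, and this gives all polynomial maps.

\smallskip
Section~\ref{S:prelim} fixes the framework. Linear maps are treated in
Section~\ref{S:lin}, and nonlinear maps and stabilization in
Section~\ref{S:nonlin}. The boundary layer analysis, which does not depend
on those two sections, is placed in the Appendix.

\subsection*{Notation}
We write $(\cdot,\cdot)$ and $|\cdot|$ for the scalar product and the
norm of~$L^2(\Omega)$, and $|\cdot|_\infty$ for the norm
of~$L^\infty(\Omega)$. The symmetric part of~$\nabla u$ is~$Du$. For
vector fields, $[a,w]=\adv{a}w-\adv{w}a$; for operators, $[X,Y]=XY-YX$.
Given $a,b\in H$, we denote by $b\bx a$ the operator $w\mapsto(w,a)b$.
We fix $\varphi\in C^\infty(\bar\Omega)$ that is positive in~$\Omega$ and
equals the distance to~$\Gamma$ in a collar of~$\Gamma$, and we put
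$n=\nabla\varphi$.

\section{Preliminaries}\label{S:prelim}

\subsection{Functional spaces and solutions}
After rescaling time and velocity and shrinking~$\omega$, we may assume
that $\nu=1$ and that~$\omega$ is a ball with $\bar\omega\subset\Omega$.
Let~$\cV$ be the space of divergence-free fields in~$C_0^\infty(\Omega)$.
Its closures in~$L^2$ and~$H^1$ are~$H$ and~$V$, and $|u|_V=|\nabla u|$.
We put $H^\infty=H\cap C^\infty(\bar\Omega)$. Let~$\Pi$ be the orthogonal
projection onto~$H$, let $L=-\Pi\Delta$ be the Stokes operator, and
let~$\Pi_N$ be the projection onto its first~$N$ eigenfunctions.
Hardy's inequality reads $|u/\varphi|\le C_\Omega|u|_V$.

The operator~$\Pi$ is bounded in every Sobolev space $H^m(\Omega)$. Off
the diagonal, its kernel consists of second derivatives of the Neumann
function. It is harmonic in each variable and has the same singularity as
in the whole space. Consequently:
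\begin{itemize}
\item[(P)] If $x\in\Omega$, $\alpha\in\R^d\setminus\{0\}$, and $S\ne0$ is
a traceless symmetric matrix, then $\Pi(\alpha\delta_x)$ and
$\Pi\diver(S\delta_x)$ are harmonic in $\Omega\setminus\{x\}$ and do not
vanish identically on any open subset of it.
\end{itemize}
For smooth divergence-free fields, with or without boundary conditions, set
$$
\cN(U)=\Pi\bigl(U_t-\Delta U+\adv{U}U\bigr),\qquad
\B(a)w=\Pi\bigl(\adv{a}w+\adv{w}a\bigr)=\Pi\diver(a\otimes w+w\otimes a).
$$
If $a\in H^\infty$, the formal adjoint of~$\B(a)$ on~$H^\infty$ is
$\B^*(a)q=-2\Pi((Dq)a)$. We will use the space
$\cA=\Pi C_0^\infty(\omega,\R^d)$, whose elements have the form
$f+\nabla\psi$ with $\supp f\subset\omega$. For time-dependent fields
of this form,
\begin{equation}\label{pot}
\cN(f+\nabla\psi)=\Pi\zeta,\qquad
\zeta=f_t-\Delta f+\adv{f}(f+\nabla\psi)+\adv{\nabla\psi}f ,
\end{equation}
and $\supp\zeta\subset\supp f$.

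By a \emph{solution} on $[s,t]$ with a force $f\in L^\infty((s,t),L^2)$
we always mean a Leray--Hopf solution. This is a weak solution in
$C_w([s,t],H)\cap L^2((s,t),V)$ satisfying the energy inequality from the
time~$s$ and from almost every later time. It can thus be restarted at
almost every time. We use the following classical facts,
see~\cite{Sohr,Temam}. Let~$U$ be a smooth divergence-free field vanishing
on~$\Gamma$, and put $\rho=u-U$, $R=\Pi f-\cN(U)$. Then
\begin{equation}\label{rel}
\tfrac12|\rho(t)|^2\le e(t):=\tfrac12|\rho(s)|^2+\int_s^t
\bigl((R,\rho)-|\rho|_V^2-(\adv{\rho}U,\rho)\bigr)\,{\rm d}r ,
\end{equation}
and therefore
\begin{equation}\label{gron}
|\rho(t)|\le\Bigl(|\rho(s)|+\int_s^t|R|\,{\rm d}r\Bigr)
\exp\int_s^t|\nabla U|_\infty\,{\rm d}r .
\end{equation}
A solution is \emph{strong} if it belongs to
$C([s,t],V)\cap L^2((s,t),{\rm D}(L))$. Strong solutions exist for a time
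depending only on~$|u(s)|_V$ and $\sup|f|$, are stable under small
perturbations of the data in~$V$, and have the backward uniqueness
property~\cite{BaTa}. If~$U$ is a strong solution with the same force
as~$u$, then
\begin{equation}\label{ws}
|\rho(t)|^2+\int_s^t|\rho|_V^2\,{\rm d}r\le|\rho(s)|^2
\exp\Bigl(C\int_s^t|U|_V^4\,{\rm d}r\Bigr).
\end{equation}

\begin{lemma}\label{L:group}
For $a\in H^\infty$, the operator~$\B(a)$ extends to the generator of a
strongly continuous group~$e^{t\B(a)}$ on~$H$. This group
preserves~$H^\infty$, and~$\cV$ is a core for the generator.
\end{lemma}

\begin{proof}
The flow of~$a$ consists of volume-preserving diffeomorphisms
of~$\bar\Omega$. Pull-back of vector fields by this flow is a strongly
continuous group on each space $H\cap H^m$, with generator $[a,\cdot]$.
It preserves~$\cV$, which is dense in~$H$ and is thus a core. The
difference $\B(a)w-[a,w]=2\Pi\adv{w}a$ is a bounded operator in each of
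these spaces, so the bounded perturbation theorem applies.
\end{proof}

\subsection{Setting of the problem}
Fix an arbitrary number~$h_0$. From now on $h:\R\to H$ is measurable and
$|h(t)|\le h_0$.

\begin{definition}
Let $K\subset H$ be compact and $\Phi\in C(K,H)$. A control
$\zeta\in C_0^\infty((t_0,t_1)\times\omega)$ \emph{$\e$-realizes}~$\Phi$
on $(t_0,t_1)$ if there is $\delta>0$, called a \emph{tolerance}, with the
following property. Whenever $|s-t_0|\le\delta$, $|t-t_1|\le\delta$,
$u_0\in K$, and~$u$ is a solution on $[s,t]$ with the force $h+\zeta$,
$$
|u(s)-u_0|\le\delta\quad\Longrightarrow\quad|u(t)-\Phi(u_0)|\le\e .
$$
We call~$\Phi$ \emph{attainable} if, for each $\e>0$, it is $\e$-realized
on an interval of length less than~$\e$, with a control and a tolerance
that do not depend on~$h$. A map $H\to H$ is attainable if its restrictions
to all compact sets are.
\end{definition}

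Since~$h$ is arbitrary, the control for an attainable map can be shifted
in time.

\begin{lemma}\label{L:comp}
Let~$\zeta_2$ $\e$-realize~$\Phi_2|_{\Phi_1(K)}$ on $(t_1,t_2)$ with
tolerance~$\delta$, and let~$\zeta_1$ $\delta$-realize~$\Phi_1|_K$ on
$(t_0,t_1)$. Then $\zeta_1+\zeta_2$ $\e$-realizes $\Phi_2\circ\Phi_1$ on
$(t_0,t_2)$. Compositions and uniform limits of attainable maps are
attainable, and so are strong limits of sequences of attainable linear
operators.
\end{lemma}

\begin{proof}
For the first claim, restart the solution at a time close to~$t_1$, where
both controls vanish. The rest follows from the definition, because
strongly convergent sequences of operators converge uniformly on compact
sets.
\end{proof}

Our task is to show that every continuous map is attainable.

\section{Main result for linear maps}\label{S:lin}

\begin{theorem}\label{T:lin}
Every continuous affine map $H\to H$ is attainable.
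\end{theorem}

The proof occupies this section and is completed at its end.

\subsection{Linearized Euler flows}

\begin{lemma}\label{L:basic}
The translation $u\mapsto u+\xi$ is attainable for any $\xi\in\cV$
supported in~$\omega$. The operator~$e^{\B(a)}$ is attainable for any
$a\in\cA$.
\end{lemma}

\begin{proof}
Given a compact set~$K$ and $\gamma\in(0,\frac14)$, choose a finite
$\gamma$-net $F\subset\cV$ for~$K$. Let $\beta\in C_0^\infty(0,\tau)$ with
$\int\beta^2=1$, and put $\vartheta(t)=\int_{-\infty}^t\beta^2$. For the
translation, apply~\eqref{gron} with $U=v+\vartheta\xi$, $v\in F$, and
$\zeta=\beta^2\xi$. Both~$|\nabla U|_\infty$ and~$|R|$ are bounded
uniformly in~$\tau$, so it suffices to take~$\gamma$ and then~$\tau$ small.

For the second claim we may consider~$e^{-\B(a)}$. For $v\in F$, the curve
$e^{-r\B(a)}v$, $0\le r\le1$, is $C^1$ in~$H$ and continuous in the graph
norm. Approximate it by Bernstein polynomials and use that~$\cV$ is a
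core. This gives a polynomial~$w_v(r)$ with coefficients in~$\cV$ such that
$$
w_v(0)=v,\qquad |w_v(1)-e^{-\B(a)}v|\le\gamma,\qquad
|w_v'+\B(a)w_v|\le\gamma\ \text{ on }[0,1].
$$
Put $U_v=\beta^2a+w_v(\vartheta)$. By~\eqref{pot},
$\cN(\beta^2a)=\Pi\zeta_1$ with
$\zeta_1\in C_0^\infty((0,\tau)\times\omega)$, and
$$
\cN(U_v)=\Pi\zeta_1+\beta^2\bigl(w_v'+\B(a)w_v\bigr)(\vartheta)+O(1)
$$
uniformly in~$\tau$. Hence, for small~$\tau$ and $I=[-\tau,2\tau]$,
$$
\int_I|h+\Pi\zeta_1-\cN(U_v)|\,{\rm d}t\le2\gamma,\qquad
\int_I|\nabla U_v|_\infty\,{\rm d}t\le|\nabla a|_\infty+1 .
$$
All the fields~$U_v$ have the same trace $\beta^2a|_\Gamma$, and
$a|_\Gamma$ is a surface gradient. Proposition~\ref{P:wall} provides a
control~$\zeta_0$, common to all $v\in F$, with the following effect. If
$(0,\tau)\subset[s,t]\subset I$, then every solution with the force
$h+\zeta_1+\zeta_0$ and $|u(s)-v|\le2\gamma$ satisfies
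$|u(t)-w_v(1)|\le C\gamma$. As~$C$ depends only on~$a$, the lemma follows.
\end{proof}

Let~$\g$ be the set of bounded operators~$X$ on~$H$ such that~$e^{tX}$ is
attainable for all $t\in\R$. We call a bounded operator~$C$
\emph{smoothing} if~$C$ and~$C^*$ map~$H$ to~$H^\infty$ or, equivalently,
if~$C\Pi$ has a kernel in $C^\infty(\bar\Omega\times\bar\Omega)$. This
class is stable under left and right multiplication by operators that are
continuous on~$H^\infty$ together with their formal adjoints. Let~$\g_0$
be the set of smoothing elements of~$\g$.

\begin{lemma}\label{L:lie}
{\rm(i)} $\g$ is a Lie algebra. It is closed under weak limits of bounded
sequences and under conjugation by~$e^{\B(a)}$, $a\in\cA$.

{\rm(ii)} If $C\in\g_0$ and $a\in\cA$, then $[\B(a),C]\in\g_0$.

{\rm(iii)} Let $H_1\subset H$ be a closed infinite-dimensional subspace
such that $b\bx a\in\g$ for all $b\in H_1$ and $a\in H$. Then $I+X$ is
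attainable for every bounded operator $X:H\to H_1$.
\end{lemma}

\begin{proof}
(i) By Lemmas~\ref{L:comp} and~\ref{L:basic} and the product formulas for
the exponentials of a sum and of a commutator of bounded operators, $\g$~is
a Lie algebra invariant under the conjugations. It is closed under bounded
strong limits, since the exponentials then converge strongly. If a bounded
sequence converges weakly, then suitable convex combinations converge
strongly, by Mazur's lemma and the separability of~$H$.

(ii) The operators $t^{-1}(e^{t\B(a)}Ce^{-t\B(a)}-C)$ belong to~$\g$. They
remain bounded as $t\to0$, because $\B(a)C$ and $C\B(a)$ are bounded, and
they converge weakly to $[\B(a),C]$.

(iii) Taking strong limits, we may assume that~$X$ has finite rank. We may
also assume that $I+X$ is singular. Indeed, $X$~can be replaced by
$X-e_j\bx e_j$, where $e_j\in H_1\cap\ker X$ is an orthonormal sequence.
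Let~$F$ be a finite-dimensional space containing the ranges of~$X$
and~$X^*$. Consider the operators $I+Y$ with positive determinant,
where~$Y$ maps~$F$ to $F\cap H_1$ and vanishes on~$F^\bot$. They form a
connected Lie group whose Lie algebra lies in~$\g$, so they are products of
attainable exponentials. The closure of this group contains $I+X$.
\end{proof}

\subsection{Operators of rank one}
Let $\cR=\{\kappa\in H:D\kappa=0\}$ be the space of rigid motions tangent
to~$\Gamma$. It is finite-dimensional, and it is trivial unless~$\Omega$
has a rotational symmetry.

\begin{proposition}\label{P:rank}
We have $b\bx a\in\g$ for all $b\in\cR^\bot$ and $a\in H$.
\end{proposition}

Two lemmas precede the proof. In them, $\alpha$ is a vector field and~$S$
is a field of symmetric matrices.

\begin{lemma}\label{L:module}
Let $Mw=\Pi\diver((\alpha\cdot w)S)$, where $\alpha,S\in C_0^\infty(\omega)$.
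If $C\in\g_0$, then $MC\in\g_0$ and $CM\in\g_0$.
\end{lemma}

\begin{proof}
{\it Step 1: Waves}. We complexify all spaces and let $\mu\to\infty$. A
family of fields is called a \emph{wave} of order~$p$, frequency
$k\in\R^d\setminus\{0\}$, and amplitude~$f_0$ if, for any~$m$ and~$N$, it
coincides up to $O(\mu^{-N})$ in~$H^m$ with a finite sum
$e^{i\mu k\cdot x}\sum_{j\ge0}\mu^{p-j}f_j$, where
$f_j\in C_0^\infty(\omega)$. The operator~$\Pi$ takes it to a wave of the
same order and frequency, whose amplitude is the component of~$f_0$
orthogonal to~$k$. To see this, solve the Neumann problem for the pressure
by a sum of the same form, term by term, and apply the elliptic estimate to
the remainder.

Let $e_1,e_2\in\R^d$ be orthonormal. In the corresponding coordinates put
$\nabla^\bot=e_2\p_1-e_1\p_2$, and let $k^\bot$ be the rotation of~$k$
by~$\pi/2$ in the plane $(e_1,e_2)$. For real $\chi_j\in C_0^\infty(\omega)$
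define
$$
k_1=e_1,\quad k_2=e_2,\quad k_3=-e_1-e_2,\qquad
\xi_j=(i\mu)^{-1}\nabla^\bot(\chi_je^{i\mu k_j\cdot x}),\qquad X_j=\B(\xi_j).
$$
The real and imaginary parts of~$\xi_j$ belong to~$\cA$. For
$w\in H^\infty$, the field~$X_jw$ is a wave of order~$1$, frequency~$k_j$,
and amplitude $i\chi_j(k_j\cdot w)k_j^\bot$. Next, let $l\ne-k_j$ lie in
the plane $(e_1,e_2)$. Then~$X_j$ takes a wave of order~$p$, frequency~$l$,
and amplitude $f\,l^\bot$ to a wave of order $p+1$, frequency $k_j+l$, and
amplitude
\begin{equation}\label{triad}
i\chi_jf\,(k_j^\bot\cdot l)\,\frac{|l|^2-|k_j|^2}{|k_j+l|^2}\,(k_j+l)^\bot .
\end{equation}
So $X_2X_3w$ has order~$2$, frequency~$-k_1$, and amplitude
$\chi_2\chi_3(k_3\cdot w)e_2$. On the other hand, $|k_1|=|k_2|$,
and~\eqref{triad} shows that $X_2X_1w$, of frequency~$-k_3$, has only
order~$1$. When the third operator is applied in its divergence form, the
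phases cancel before differentiation. Thus, in~$H$,
\begin{equation}\label{limits}
\mu^{-2}X_1X_2X_3w\to M_0w:=2\Pi\diver\bigl(\chi_1\chi_2\chi_3(k_3\cdot w)
\,e_2\otimes e_2\bigr),\qquad \mu^{-2}X_3X_2X_1w\to0 .
\end{equation}
The formula for~$\B^*$ contains no derivative of~$\xi_j$. Hence, for
distinct $j,k,l$ and some~$m$, we have the following bounds in the norm of
operators from $H\cap H^m$ to~$H$:
\begin{equation}\label{orders}
\begin{aligned}
X_j&=O(\mu),& X_jX_k&=O(\mu^2),& X_jX_kX_l&=O(\mu^2),\\
X_j^*&=O(1),& X_j^*X_k^*&=O(\mu),& X_j^*X_k^*X_l^*&=O(\mu^2).
\end{aligned}
\end{equation}

{\it Step 2: Commutators}. By Lemma~\ref{L:lie}(ii), the operator
$Z=\mu^{-2}[X_1,[X_2,[X_3,C]]]$ lies in $\g+i\g$. It is a sum of eight
terms, in each of which some of the~$X_j$ stand to the left of~$C$ and the
others to the right. Since~$C$ has a smooth kernel, \eqref{orders} shows
that every term is bounded on~$H$ uniformly in~$\mu$.

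Apply~$Z$ to $w\in H^\infty$. In the six terms with factors on both sides,
$C$~acts on a wave. Integration by parts shows that the result is
$O(\mu^{-N})$ in every~$H^m$, so these terms tend to zero. What remains is
$\mu^{-2}(X_1X_2X_3C-CX_3X_2X_1)w$, which tends to $M_0Cw$
by~\eqref{limits}. Therefore $\operatorname{Re}Z\to M_0C$ weakly, and
$M_0C\in\g$. Exchanging~$X_1$ and~$X_3$ gives the limit $-CM_0$.

The product $\chi_1\chi_2\chi_3$ is an arbitrary function
in~$C_0^\infty(\omega)$. For fixed~$e_2$, the vectors $e_1+e_2$ span~$\R^d$
as~$e_1$ varies, and the matrices $e_2\otimes e_2$ span the symmetric
matrices as~$e_2$ varies. So~$M$ is a finite sum of operators of the
form~$M_0$.
\end{proof}

\begin{lemma}\label{L:local}
There is a ball $\omega'\subset\omega$ such that
$(\Pi\diver S)\bx(\Pi\alpha)\in\g$ for all $\alpha,S\in C_0^\infty(\omega')$.
\end{lemma}

\begin{proof}
{\it Step 1: A non-zero element of~$\g_0$}. Let $\xi,\xi'\in\cV$ be
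supported inside disjoint closed balls $O,O'\subset\omega$, and put
$X=\B(\xi)$, $Y=\B(\xi')$. The kernel of~$\Pi$ is smooth on $O\times O'$.
Hence all derivatives of~$Yw$ and~$Y^*w$ on~$O$ are bounded by multiples
of~$|w|$, and likewise for~$X$ on~$O'$. It follows that $C=[X,Y]$ is
smoothing. On~$H^\infty$, and so on~$H$,
$$
e^{sX}e^{sY}-e^{sY}e^{sX}=\int_0^s\!\!\int_0^s
e^{(s-t)Y}e^{rX}Ce^{(s-r)X}e^{tY}\,{\rm d}r\,{\rm d}t .
$$
As~$C$ is compact, the attainable operator
$G(s)=e^{sX}e^{sY}e^{-sX}e^{-sY}$ equals $I+s^2C+o(s^2)$ in norm. Thus
$G(\sqrt{t/j})^j\to e^{tC}$ for $t>0$. Exchanging~$X$ and~$Y$ covers
$t<0$, and we get $C\in\g_0$.

Choose~$\xi'$ whose first two components have different $L^2$ norms. We have
$Y\xi'=2\diver(\xi'\otimes\xi')-\nabla p$, where
$\Delta p=2\diver\diver(\xi'\otimes\xi')$. If~$\nabla p$ vanished
outside~$O'$, then~$\Delta p$ would be orthogonal to the harmonic function
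$x_1^2-x_2^2$, contrary to the choice of~$\xi'$. By analyticity, $Y\xi'$ is
not identically zero in~$O$. Step~1 of the previous proof, with $w=Y\xi'$,
now provides~$\xi$ for which $\curl XY\xi'\not\equiv0$ in~$O$. Since
$YX\xi'$ is curl-free in~$O$, there are $x_0\in\omega$ and
$\alpha_0\in\R^d$ such that $\alpha_0\cdot(C\xi')(x_0)\ne0$.

{\it Step 2: Concentration at a point}. Define
$a_0\in H^\infty\setminus\{0\}$ by $(w,a_0)=\alpha_0\cdot(Cw)(x_0)$. It
lies in the closure of the range of~$C^*$, so it is curl-free, and hence
harmonic, in the connected set $\Omega\setminus(O\cup O')$. If~$Da_0$
vanished in~$\omega$, then~$a_0$ would be constant in~$\omega$, and thus
in~$\Omega$. But~$H$ contains no non-zero constants. So $Da_0\not\equiv0$
in~$\omega$. Fix a traceless symmetric matrix $S_0\ne0$ and put
$f=\Pi\diver(S_0\delta_{x_0})$. By~(P), there is a ball
$\omega'\subset\omega\setminus\{x_0\}$ in which~$f$ and~$Da_0$ have no zeros.

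Let $M_jw=\Pi\diver(\chi_j(\alpha_0\cdot w)S_0)$, where the~$\chi_j$ are
mollifiers tending to~$\delta_{x_0}$. Let~$M$ and~$M'$ be as in
Lemma~\ref{L:module}, with coefficients supported in~$\omega'$. The kernel
of~$\Pi$ being smooth off the diagonal, $MM_jC\to(Mf)\bx a_0$ in norm.
By Lemma~\ref{L:module}, $(Mf)\bx a_0\in\g_0$, and then
$(Mf)\bx(M'^*a_0)\in\g_0$. It remains to note that
$$
Mf=\Pi\diver((\alpha\cdot f)S),\qquad M'^*a_0=-\Pi((S':Da_0)\alpha'),
$$
and that the factors $\alpha\cdot f$ and $S':Da_0$ can be made equal to~$1$
and~$-1$ on any compact subset of~$\omega'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:rank}]
{\it Step 1: Two invariant subspaces}. Choose $\xi\in\cV$ supported
in~$\omega'$ such that $e=\Delta\xi=2\diver D\xi$ has norm~$1$. By
Lemma~\ref{L:local}, the projection $P=e\bx e$ belongs to~$\g$. For
$C\in\g$ we have $[P,[P,C]]=PC+CP-2PCP$ and $PCP\in\R P$. So $PC+CP$ and
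$PC-CP$ are in~$\g$, whence $PC,CP\in\g$. Consider the closed subspaces
$$
H_l=\{b\in H: b\bx e\in\g\},\qquad H_r=\{b\in H: e\bx b\in\g\}.
$$
For $G=e^{t\B(a)}$ with $a\in\cA$,
$$
G(b\bx e)G^{-1}P=(G^{-1}e,e)\,(Gb)\bx e,\qquad
PG^{-1}(e\bx b)G=(G^{-1}e,e)\,e\bx(G^*b).
$$
The scalar factor is non-zero for small~$t$. Hence $GH_l\subset H_l$ and
$G^*H_r\subset H_r$ for small~$t$, and then for all~$t$. Moreover,
\begin{equation}\label{cross}
[b\bx e,\,e\bx b']=b\bx b'-(b,b')\,e\bx e .
\end{equation}
It thus suffices to prove that $H_r^\bot=\{0\}$ and $H_l^\bot\subset\cR$.

Let $\cA'=\Pi C_0^\infty(\omega',\R^d)$. By~(P), the values~$a(x)$ of the
fields $a\in\cA'$ span~$\R^d$ at every $x\in\Omega$. So the orbits of the
group generated by their flows are open, and~$\Omega$ is a single orbit. In
particular, \emph{a subset of~$\Omega$ that is invariant under these flows
and disjoint from~$\omega'$ is empty}. Note also that~$\nabla a$ is
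symmetric outside~$\omega'$. The equations below are understood in the sense
of distributions in $\R\times\Omega$.

{\it Step 2: The space~$H_r^\bot$}. It is invariant under~$e^{t\B(a)}$,
and its elements vanish in~$\omega'$ by Lemma~\ref{L:local}. Let
$w(t)=e^{-t\B(a)}w_0$, where $w_0\in H_r^\bot$ and $a\in\cA'$. Since~$w$
vanishes wherever~$\nabla a$ is not symmetric, the field
$w_t+\adv{a}w+\sum_jw_j\nabla a_j$ is a gradient. This means that the
vorticity two-form of~$w$ is transported by the flow of~$a$. The union of
the supports of $\curl w_0$, $w_0\in H_r^\bot$, is therefore invariant, and
so it is empty. Thus~$w_0$ is harmonic and vanishes in~$\omega'$, which
gives $w_0=0$.

{\it Step 3: The space~$H_l^\bot$}. It is invariant under the adjoint
groups, and its elements satisfy $Dq=0$ in~$\omega'$ by
Lemma~\ref{L:local}. Write $q=\kappa+y$, where~$\kappa$ is a rigid motion
of~$\R^d$ and $y=0$ in~$\omega'$. Let $q(t)=(e^{t\B(a)})^*q_0$, where
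$q_0\in H_l^\bot$ and $a\in\cA'$. Then $q_t+2(Dy)a$ is a gradient. As~$y$
vanishes wherever~$\nabla a$ is not symmetric, we have
$2(Dy)a=[a,y]+\nabla(a\cdot y)$. So $q_t+[a,y]$ is a divergence-free
gradient, and it is harmonic in~$x$. The field $y_t+[a,y]$ differs from it
by an affine function of~$x$ and vanishes in~$\omega'$. Hence
$y_t+[a,y]=0$, that is, $y$~is transported by the flow. Considering
supports as before, we find $y=0$. Thus $q_0\in\cR$.
\end{proof}

\subsection{Friction at the wall}
So far, neither the viscous decay of the initial state nor its
self-interaction has been used. The next lemma makes both available.

\begin{lemma}\label{L:free}
For any $C_0>0$ there is $\sigma\in(0,\frac12)$ with the following property.
Let $K\subset H$ be compact and $\Phi\in C(K,H)$. Suppose that for all
large~$\mu$ there are attainable linear operators $G_\mu,G_\mu'$ and smooth
divergence-free fields $U=U_{\mu,v}$, $v\in K$, on
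$[0,\mu^{-2}]\times\bar\Omega$ that vanish on~$\Gamma$ and satisfy
\begin{equation}\label{free}
U(0)=G_\mu v,\quad |U|_\infty+|\varphi\nabla U|_\infty\le C_0\mu,\quad
|\nabla U|_\infty\le C_0\mu^2,\quad |\cN(U)|\le C_0\mu^{3/2}.
\end{equation}
If the norms of~$G_\mu'$ are bounded and
$G_\mu'U_{\mu,v}(\sigma\mu^{-2})\to\Phi(v)$ uniformly on~$K$, then~$\Phi$
is attainable.
\end{lemma}

\begin{proof}
Let $U+r$ be the strong solution with the force~$h$ and $r(0)=0$. By
Hardy's inequality, $|\B(U)r|\le C\mu|r|_V$. Multiplying the equation
for~$r$ by~$Lr$, we get
$$
\frac{\rm d}{{\rm d}t}|r|_V^2\le C\bigl(\mu^2|r|_V^2+|r|_V^6+\mu^3\bigr).
$$
The function $y(s)=\mu^{-1}|r(s\mu^{-2})|_V^2$ thus satisfies
$y'\le C(y+y^3+1)$ and $y(0)=0$. Choose~$\sigma$ so that this forces
$y\le1$ on $[0,2\sigma]$. Then, for all~$v$ and~$h$, the strong solution
exists on $[0,2\sigma\mu^{-2}]$ and stays in a ball~$K_\mu$ of~$V$, which
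is compact in~$H$. By~\eqref{gron}, $|r|\le C\mu^{-1/2}$.

Fix $\e>0$ and a large~$\mu$. Take a short control that $\e$-realizes
$G_\mu'|_{K_\mu}$, with tolerance~$\delta$. By~\eqref{ws}, there is
$\delta'>0$ such that uncontrolled solutions starting $\delta'$-close
to~$G_\mu v$ stay $\delta$-close to the strong solution. Take a short
control that $\delta'$-realizes~$G_\mu|_K$. Apply the latter control, wait
for the time~$\sigma\mu^{-2}$, and apply the former. The solution can be
restarted arbitrarily close to both ends of the pause. So the final state
is within $2\e+C\mu^{-1/2}$ of $G_\mu'U_{\mu,v}(\sigma\mu^{-2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:lin}]
{\it Step 1}. By Proposition~\ref{P:rank} and Lemma~\ref{L:lie}(iii), the
operators $I+X$ with $X:H\to\cR^\bot$ are attainable. Suppose that
$\cR\ne\{0\}$, and let~$Q$ be a projection along~$\cR^\bot$ onto a
complement contained in~$\cV$. For $\kappa\in\cR$, define $b_\kappa\in QH$ by
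$(b_\kappa,\kappa')=\int_\Gamma\kappa\cdot\kappa'$ for all $\kappa'\in\cR$.
A rigid motion vanishing on~$\Gamma$ is zero, so the vectors~$b_\kappa$
fill~$QH$.

Fix $\kappa\ne0$. Its flow consists of isometries of~$\Omega$, so
$\kappa\cdot n=0$ in the collar. Let $\chi(\varphi)$ be a cut-off function
supported in the collar and equal to~$1$ near~$\Gamma$. Put
$$
Y_s=\mu\,\vartheta(s,\mu\varphi)\chi(\varphi)\kappa,\qquad
\vartheta(s,z)=(1+s)^{-3/2}z\exp\Bigl(-\frac{z^2}{4(1+s)}\Bigr).
$$
We have $\vartheta_s=\vartheta_{zz}$ and
$\int_0^\infty\vartheta\,{\rm d}z=m(s):=2(1+s)^{-1/2}$. The field~$Y_s$
belongs to~$V$. As $\mu\to\infty$, we have $QY_s\to m(s)b_\kappa$,
$|Y_s|\to\infty$, and $Y_s/|Y_s|\to0$ weakly.

Let~$K$ be a compact subset of a finite-dimensional subspace of
$V\cap H^\infty$, and let~$\ell$ be a bounded linear functional on~$H$ with
$|\ell|\le1$ on~$K$. Set
\begin{gather*}
G_\mu v=v+\ell(v)(I-Q)Y_0,\qquad
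G_\mu'w=w-\frac{(w,Y_\sigma)}{|Y_\sigma|^2}(I-Q)Y_\sigma,\\
U(t)=v-\ell(v)QY_0+\ell(v)Y_{\mu^2t}.
\end{gather*}
Both operators are attainable, and the norm of~$G_\mu'$ is bounded. In
$(\p_t-\Delta)Y_{\mu^2t}$ the terms of order~$\mu^3$ cancel, and
$\adv{Y_s}Y_s=(\mu\vartheta\chi)^2\adv{\kappa}\kappa$. So these two fields
are $O(\mu^2e^{-\mu\varphi})$, and their $L^2$ norms are $O(\mu^{3/2})$.
The other terms of~$\cN(U)$ are~$O(\mu)$, because
$v-\ell(v)QY_0=O(\varphi)$. Thus~\eqref{free} holds for large~$\mu$,
with~$C_0$, and hence~$\sigma$, independent of~$K$ and~$\ell$.
Lemma~\ref{L:free} shows that
$$
\Phi(v)=\lim_{\mu\to\infty}G_\mu'U(\sigma\mu^{-2})
=v-(m(0)-m(\sigma))\,\ell(v)\,b_\kappa
$$
is attainable on~$K$.

{\it Step 2}. The operators $Q+(I-Q)\Pi_N=I-(I-Q)(I-\Pi_N)$ are attainable,
have finite-dimensional range in $V\cap H^\infty$, and tend strongly to~$I$.
Hence~$\Phi$ is attainable on any compact set on which $|\ell|<1$. Take a
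unit vector $e\in\cR^\bot$ orthogonal to~$b_\kappa$, and let~$\ell$ be a
small multiple of $(\cdot,e)$. Then $\ell\circ\Phi=\ell$, so~$\Phi$ can be
iterated any number of times. It follows that
$e^{t\,b_\kappa\bx e}=I+t\,b_\kappa\bx e$ is attainable for all~$t$, that
is, $b_\kappa\bx e\in\g$.

By~\eqref{cross} and Proposition~\ref{P:rank}, the algebra~$\g$ contains
every operator of rank one, whether or not~$\cR$ is trivial. By
Lemma~\ref{L:lie}(iii), all bounded operators are attainable. Conjugating
a translation from Lemma~\ref{L:basic} by invertible operators, we obtain
all translations.
\end{proof}

\section{Nonlinear maps and stabilization}\label{S:nonlin}

\subsection{Main result}

\begin{theorem}\label{T:main}
Let $h\in L^\infty(\R,H)$, $t_0<t_1$, and $\e>0$. For any compact set
$K\subset H$ and any $\Phi\in C(K,H)$ there is a control that
$\e$-realizes~$\Phi$ on $(t_0,t_1)$.
\end{theorem}

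The theorem is a consequence of the following proposition, proved in
Section~\ref{S:poly}.

\begin{proposition}\label{P:all}
Every continuous map from a compact subset of~$H$ to~$H$ is attainable.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T:main}]
There is $T_0>0$ such that uncontrolled strong solutions starting in the
unit ball of~$V$, at any time, exist for the time~$T_0$ and stay in a
ball~$K'$ of~$V$. By Lemma~\ref{L:comp}, we may split the interval and
assume that $t_1-t_0\le T_0$.

Let $G=cL^{-1}$, where $c>0$ is so small that~$GK$ lies in the unit ball
of~$V$. Denote by $\tilde u(t;u_0)$ the uncontrolled solution equal
to~$Gu_0$ at time~$t_0$. By backward uniqueness, the continuous map
$u_0\mapsto\tilde u(t_1;u_0)$ is injective on~$K$. By the Tietze--Dugundji
theorem, there is $\Psi\in C(K',H)$ such that
$\Psi(\tilde u(t_1;u_0))=\Phi(u_0)$.

Proposition~\ref{P:all} gives a control that $(\e/2)$-realizes~$\Psi$ on
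an interval $(t_1-\tau,t_1)$, with some tolerance~$\delta$. We take~$\tau$
so small that $|\Psi(\tilde u(t_1-\tau;u_0))-\Phi(u_0)|\le\e/2$ on~$K$.
Next, we realize~$G$ on an interval $(t_0,t_0+\tau')$. If the error
and~$\tau'$ are small enough, then by~\eqref{ws} the resulting solution is
$\delta$-close to $\tilde u(t_1-\tau;u_0)$ at all times near $t_1-\tau$.
The sum of the two controls has the required property.
\end{proof}

Part~(a) of the Main Theorem is the case $(t_0,t_1)=(0,T)$.

\begin{corollary}\label{C:stab}
Part~{\rm(b)} of the Main Theorem holds.
\end{corollary}

\begin{proof}
Let $\e\le1$, $\tau_j=2^{-j-1}\e$, and $J=\bigcup_{j\ge0}[j,j+\tau_j]$. We
construct the control on consecutive unit intervals, together with compact
sets~$K_j$, starting from $K_0=K$. Given~$K_j$, Theorem~\ref{T:main}
provides a control that $\e_j$-realizes on $(j,j+\tau_j)$ the constant map
$K_j\to\{\hat u(j+\tau_j)\}$. We put $\zeta=0$ on $[j+\tau_j,j+1]$.
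By~\eqref{ws}, a solution starting from~$K_j$ satisfies
$$
\sup_{[j+\tau_j,j+1]}|u-\hat u|^2+\int_{j+\tau_j}^{j+1}|u-\hat u|_V^2\,{\rm d}t
\le C_j\e_j^2 ,
$$
where~$C_j$ depends only on~$\hat u$. For small~$\e_j$ this
gives~\eqref{decay} on $(j+\tau_j,j+1)$. It also allows us to restart~$u$
at a time when $|u-\hat u|_V$ is small. From then on~$u$ is strong, and
$|u-\hat u|_V\le1$ up to and slightly beyond the time $j+1$. So we may take
for~$K_{j+1}$ a ball of~$V$.

If $d=2$, the values $u(j+1)$ of all solutions with $|u(0)|\le j+1$ form a
bounded set in~$V$, by parabolic smoothing. We enlarge~$K_{j+1}$ so that it
contains them.
\end{proof}

Clearly, $e^{-\lambda t}$ can be replaced in this proof by any positive
decreasing function. In dimension two, solutions are unique, and we write
$\Sigma^\zeta_T$ for the map $u(0)\mapsto u(T)$. The next corollary shows
that Theorem~\ref{T:main} is sharp and that the statistics of a flow can be
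prescribed.

\begin{corollary}\label{C:2D}
Let $d=2$ and $T>0$, and let~$\zeta$ range over
$C_0^\infty((0,T)\times\omega)$.
\begin{itemize}
\item[\rm(i)] Let $B\subset H$ be a closed ball. A map $\Phi:B\to H$ is a
uniform limit of maps~$\Sigma_T^\zeta$ if and only if it is continuous from
the weak topology to the norm topology.
\item[\rm(ii)] If~$m_0$ is a Borel probability measure on~$H$ without
atoms, then its images under the maps~$\Sigma_T^\zeta$ are weakly dense in
the set of all Borel probability measures on~$H$.
\end{itemize}
\end{corollary}

\begin{proof}
(i) The maps~$\Sigma_T^\zeta$ have this continuity property, and it passes
to uniform limits. Conversely, $\Sigma^0_{T/2}$ is injective, so it is a
homeomorphism from~$B$ with the weak topology onto a compact subset of~$H$.
Apply Theorem~\ref{T:main} to $\Phi\circ(\Sigma^0_{T/2})^{-1}$ on $(T/2,T)$.

(ii) Any Borel probability measure on~$H$ is the image of~$m_0$ under a
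Borel map. By Lusin's theorem, this map is continuous on a compact set of
measure at least $1-\e$. Apply Theorem~\ref{T:main} to that restriction.
\end{proof}

\subsection{Proof of Proposition~\ref{P:all}}\label{S:poly}
{\it Step 1: Squaring a coordinate}. We claim that the map
\begin{equation}\label{square}
v\mapsto v+\ell(v)^2e
\end{equation}
is attainable on any compact subset~$K$ of a finite-dimensional space
$F\subset H$, for any $e\in H$ and any bounded linear functional~$\ell$.
Rescaling~$e$, we may assume that $|\ell|\le1$ on~$K$.

Fix $\xi\in\cV$ such that $b=\Pi\adv{\xi}\xi\ne0$, for instance the
field~$\xi'$ from the proof of Lemma~\ref{L:local}. Note that $(b,\xi)=0$.
Choose a bounded operator $G:H\to\cV$ of finite rank that is injective
on~$F$ and whose range is orthogonal to~$\xi$ and~$b$. Let
$b_\mu=\cE_{1/\mu}(b|_\Gamma)$ be the divergence-free extension defined
in~\eqref{lift}. Its derivatives of order~$k$ are
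$O(\mu^ke^{-\mu\varphi/2})$. Put
$$
G_\mu v=Gv+\mu\,\ell(v)\xi,\qquad
U(t)=G_\mu v-\mu^2t\,\ell(v)^2(b-b_\mu).
$$
The field~$U$ vanishes on~$\Gamma$. The two terms $\pm\mu^2\ell(v)^2b$
in~$\cN(U)$ cancel, and for $t\le\mu^{-2}$ we get
$$
\cN(U)=\mu^2\ell(v)^2\,\Pi(b_\mu-t\Delta b_\mu)+O(\mu)=O(\mu^{3/2})
\quad\text{in }H.
$$
So~\eqref{free} holds. Let~$G'$ be a bounded operator such that $G'Gv=v$
for $v\in F$, $G'\xi=0$, and $G'b=-e/\sigma$. Then
$G'U(\sigma\mu^{-2})\to v+\ell(v)^2e$ uniformly on~$K$. The claim follows
from Theorem~\ref{T:lin} and Lemma~\ref{L:free}.

{\it Step 2: Polynomials}. Let $\{e_j\}$ be an orthonormal basis of~$H$,
and let $K\subset H$ be compact. Call a list of functions
$p_1,\dots,p_m\in C(K,\R)$ attainable if the map $\sum_jp_je_j$ is. By
Theorem~\ref{T:lin}, the list $1,(u,e_1),\dots,(u,e_N)$ is attainable.
Using~\eqref{square} with $e=e_{m+1}$, we can append to an attainable list
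the square of any linear combination of its members. Since
$4pq=(p+q)^2-(p-q)^2$, any finite set of polynomials in the coordinates
$(u,e_j)$ lies in the span of an attainable list. Composing with a linear
operator, we see that all finite sums $\sum_jq_j(u)c_j$, with
polynomials~$q_j$ and vectors $c_j\in H$, are attainable. These sums are
dense in $C(K,H)$ by the Stone--Weierstrass theorem. \qed

\section{Appendix}

\subsection{Sliding walls}
The following result says that, once a suitable control is added,
estimate~\eqref{gron} essentially remains true for comparison fields that
slip along the wall. Operators with the index~$\Gamma$ are intrinsic to the
boundary.

\begin{proposition}\label{P:wall}
Let~$I$ be a compact interval, let~$\beta$ be a smooth function supported
in its interior, and let $g\in C^\infty(\Gamma)$. Let~$F$ be a finite set
of smooth divergence-free fields on $I\times\bar\Omega$, all equal to
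$\beta^2\nabla_\Gamma g$ on~$\Gamma$. Then for any $\gamma>0$ there is a
smooth control~$\zeta_0$, compactly supported in $\supp\beta\times\omega$,
with the following property. Suppose that $\supp\beta\subset[s,t]\subset I$,
$v\in F$, $u$~is a solution on $[s,t]$ with a force $f+\zeta_0$, and
$$
\delta:=|u(s)-v(s)|+\int_s^t|\Pi f-\cN(v)|\,{\rm d}r\le1 .
$$
Then
$$
|u(t)-v(t)|\le4\delta\exp\Bigl(2\int_I|\nabla v|_\infty\,{\rm d}r\Bigr)+\gamma .
$$
\end{proposition}

For a tangent field~$a$ on~$\Gamma$, the streaming velocity of
Rayleigh and Nyborg~\cite{Ray,Nyb} is
$$
\cS(a)=-\tfrac14\nabla^\Gamma_aa-\tfrac12(\diver_\Gamma a)\,a .
$$

\begin{lemma}\label{L:slip}
Every surface gradient $\nabla_\Gamma g$ is a limit in~$C^\infty(\Gamma)$
of finite sums $\sum_j\cS(a_j|_\Gamma)$ with $a_j\in\cA$.
\end{lemma}

\begin{proof}
The trace of $\Pi f=f+\nabla\psi\in\cA$ is $\nabla_\Gamma\psi$, where
$\Delta\psi=-\diver f$ and $\p_n\psi=0$. The traces of such~$\psi$,
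constants included, are dense in~$C^\infty(\Gamma)$. Indeed, let a
distribution on~$\Gamma$ annihilate them, and let~$q$ be a harmonic function
having it as Neumann datum. By Green's formula, $(q,\diver f)=0$ for all
$f\in C_0^\infty(\omega)$. So~$q$ is constant in~$\omega$, hence
in~$\Omega$, and the distribution is zero.

We may therefore use arbitrary surface gradients. For $a=\nabla_\Gamma\psi$
we have $\nabla^\Gamma_aa=\frac12\nabla_\Gamma(a\cdot a)$, whence
$\cS(a)=-\frac12\diver_\Gamma(a\otimes a)+\frac18\nabla_\Gamma(a\cdot a)$.
Choose a smooth $\varrho>0$ such that $\frac{5-d}8\varrho^2+g$ is constant.
As in Nash's construction~\cite{Nash}, let the~$\psi_j$ be the $2d$
functions $\mu^{-1}\varrho\cos\mu x_i$ and $\mu^{-1}\varrho\sin\mu x_i$. Then
$$
\sum_j\nabla_\Gamma\psi_j\otimes\nabla_\Gamma\psi_j
=\varrho^2I_\Gamma+d\mu^{-2}\nabla_\Gamma\varrho\otimes\nabla_\Gamma\varrho,
$$
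where~$I_\Gamma$ is the identity of the tangent space. As $\mu\to\infty$,
the sum $\sum_j\cS(\nabla_\Gamma\psi_j)$ tends to
$(-\frac12+\frac{d-1}8)\nabla_\Gamma\varrho^2=\nabla_\Gamma g$.
\end{proof}

Let $\eta>0$ be a small parameter. A \emph{profile} is a smooth function
$f(t,\theta,x,z)$, $z\ge0$, that is a trigonometric polynomial in~$\theta$,
is supported in the collar in~$x$, and decays exponentially in~$z$ with all
its derivatives. Functions of~$\theta$ and~$z$ are evaluated at
$$
\theta=t/\eta^2,\qquad z=\varphi(x)/\eta ,
$$
and $\overline f$ is the mean value in~$\theta$. Tangent fields on~$\Gamma$
are extended to the collar as constant along the normals and then cut off,
so that they remain orthogonal to~$n$. For a profile with $f\cdot n=0$, put
$f^\sharp=-\int_z^\infty f\,{\rm d}z'$ and
$$
\{f\}=\eta\diver(f^\sharp\otimes n-n\otimes f^\sharp)=f+\eta\hat f,\qquad
\hat f=\diver_x(f^\sharp\otimes n-n\otimes f^\sharp).
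$$
Here the divergence acts on the second index, and $\diver_x$ is taken at
fixed~$z$. The field~$\{f\}$ is divergence-free, and
$\hat f\cdot n=-\diver_\Gamma f^\sharp$ for $x\in\Gamma$. In particular,
for a tangent field~$b$ on~$\Gamma$, the field
\begin{equation}\label{lift}
\cE_\eta b=\{(1-z)e^{-z}b\}
\end{equation}
is a divergence-free extension of~$b$, because in this case
$f^\sharp=ze^{-z}b$ vanishes at $z=0$.

\subsection{Proof of Proposition~\ref{P:wall}}
{\it Step 1: The oscillation}. Approximate $\nabla_\Gamma g$ by
$S=\sum_j\cS(a_j|_\Gamma)$ as in Lemma~\ref{L:slip}, and add
$\beta^2\cE_1(S-\nabla_\Gamma g)$ to each $v\in F$. This changes the
quantities in the proposition by as little as we wish. It is thus enough to
treat the case in which $v|_\Gamma=\beta^2S$ and $\delta\le2$. With
$\varkappa=e^{i\pi/4}$, put
\begin{gather*}
\ba=\beta\sum_j2^j\cos(4^j\theta)\,a_j,\qquad
\bb=\beta\sum_j2^{-j}\sin(4^j\theta)\,a_j,\\
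f_0=-\beta\sum_j2^j\operatorname{Re}\bigl(e^{i4^j\theta-2^j\varkappa z}\bigr)
\,a_j|_\Gamma .
\end{gather*}
Then $\p_\theta\bb=\ba$, $(\p_\theta-\p_z^2)f_0=0$, and $\ba+f_0=0$ for
$x\in\Gamma$, $z=0$. The sum $\sum_j(2^jz)^2e^{-2^jz/\sqrt2}$ is bounded by
an absolute constant. So, pointwise,
$z^2|\p_zf_0|\le C\sup|\beta|\,\max_j|a_j|_\infty$, whatever the number of
terms. Replacing each~$a_j$ by~$m^2$ copies of $a_j/m$ does not change~$S$.
We may therefore assume that
\begin{equation}\label{small}
z^2|\p_zf_0|\le(2C_\Omega)^{-2}\quad\text{everywhere}.
\end{equation}
The fields~$a_j$ are now fixed. The constants below may depend on them and
on~$F$, but not on~$\eta$, $u$, or~$f$.

{\it Step 2: An approximate solution}. For $v\in F$ we construct
\begin{align*}
U&=W+v+\eta w_1+\eta^2w_2+Y,\\
W&=\eta^{-1}\ba+\nabla\psi_0+\eta\nabla\psi_1,\qquad
Y=\eta^{-1}\{f_0\}+\{f_1\}-\eta\,\cE_\eta b .
\end{align*}
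Here~$\psi_i$ is a harmonic function such that
$n\cdot(\nabla\psi_i+\hat f_i|_{z=0})=0$ on~$\Gamma$. It exists because
$n\cdot\hat f_i$ is a surface divergence, and $\overline{\nabla\psi_0}=0$.
The fields $w_1,w_2$ take values in~$H^\infty$ and are defined by
$$
w_1=-\B(\bb)v,\qquad
\p_\theta w_2=-\B(\ba)w_1-\B(\nabla\psi_0)v,\qquad\overline{w_2}=0 .
$$
The equation for~$w_2$ is solvable, since $\B(\ba)w_1$ is odd in~$\theta$.
The profile~$f_1$ will be independent of~$v$. So~\eqref{pot} gives
$\cN(W)=\Pi\zeta_0$ with a control~$\zeta_0$ independent of~$v$. By the
choice of~$w_1$ and~$w_2$,
\begin{equation}\label{outer}
\cN(U-Y)=\Pi\zeta_0+\cN(v)+O(\eta)\quad\text{in }H.
\end{equation}

The difference $\cN(U)-\cN(U-Y)$ is the projection of a finite sum of
profiles multiplied by powers of~$\eta$. In this sum we write
$\ba\cdot n=\eta z\,(\ba\cdot n)/\varphi$, and we note that
$(\ba\cdot n)/\varphi=-\diver_\Gamma\ba$ on~$\Gamma$. The coefficient
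of~$\eta^{-3}$ is $(\p_\theta-\p_z^2)f_0=0$. For $x\in\Gamma$, the
tangential part of the coefficient of~$\eta^{-2}$ is
$(\p_\theta-\p_z^2)f_1+N_0+N_1$. Here~$N_0$ is the tangential part of
$(\p_\theta-\p_z^2)\hat f_0-(2n\cdot\nabla_x+\Delta\varphi)\p_zf_0$, so that
$\overline{N_0}=0$, and
$$
N_1=\nabla^\Gamma_\ba f_0+\nabla^\Gamma_{f_0}\ba+\nabla^\Gamma_{f_0}f_0
-\Bigl(\int_0^z\diver_\Gamma(\ba+f_0)\,{\rm d}z'\Bigr)\p_zf_0 .
$$
For $x\in\Gamma$ we define~$f_1$ as the decaying solution of
\begin{equation}\label{f1}
(\p_\theta-\p_z^2)f_1=-N_0-N_1,\qquad
f_1|_{z=0}=-\beta^2S-\nabla\psi_0-\hat f_0|_{z=0},
\end{equation}
and we extend it to the collar. The data in~\eqref{f1} are tangential. Each
non-zero Fourier mode in~$\theta$ has a unique exponentially decaying
solution. For the zero mode, such a solution exists if and only if
\begin{equation}\label{solv}
\int_0^\infty z\,\overline{N_1}\,{\rm d}z=-\beta^2S .
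\end{equation}
Products of terms with different~$j$ have mean zero. After the substitution
$2^jz\to z$, the contribution of~$a_j$ to the integral is
$\beta^2(c_1\nabla^\Gamma_{a_j}a_j-c_2(\diver_\Gamma a_j)a_j)$, where
\begin{align*}
c_1&=\int_0^\infty z\bigl(\tfrac12e^{-\sqrt2z}
-\operatorname{Re}e^{-\varkappa z}\bigr)\,{\rm d}z=\tfrac14,\\
c_2&=\tfrac12\operatorname{Re}\int_0^\infty
z\Bigl(z-\frac{1-e^{-\varkappa z}}{\varkappa}\Bigr)
\bar\varkappa e^{-\bar\varkappa z}\,{\rm d}z
=\tfrac12\operatorname{Re}\bigl(2i-1-\tfrac i2\bigr)=-\tfrac12 .
\end{align*}
This contribution equals $-\beta^2\cS(a_j|_\Gamma)$, which
proves~\eqref{solv}.

Finally, let~$b$ be the trace of $\hat f_1+\nabla\psi_1+w_1+\eta w_2$. It
is tangential. With this choice, $U$~is divergence-free and vanishes
on~$\Gamma$. For $t\notin\supp\beta$ we have $U=v$ and $\zeta_0=0$.

Let~$r$ be the full coefficient of~$\eta^{-2}$. Its tangential part
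vanishes for $x\in\Gamma$, so it equals $\varphi=\eta z$ times a profile.
Its normal part equals $-\eta\nabla\int_z^\infty r\cdot n\,{\rm d}z'$ up
to~$\eta$ times a profile. Thus $\cN(U)-\cN(U-Y)$ is the projection of a
field bounded by $C\eta^{-1}e^{-c\varphi/\eta}$. By Hardy's inequality, its
norm in~$V'$ is $O(\eta^{1/2})$. In view of~\eqref{outer}, we obtain
\begin{equation}\label{res}
R:=\Pi(f+\zeta_0)-\cN(U)=R_1+R_2,\qquad R_1=\Pi f-\cN(v),\quad
|R_2|_{V'}\le C\eta^{1/2}.
\end{equation}

{\it Step 3: Stability}. The difference $\rho=u-U$ satisfies~\eqref{rel} and
the equation
\begin{equation}\label{rho}
\rho_t=R-L\rho-\B(U)\rho-\Pi\adv{\rho}\rho\quad\text{in }V'.
\end{equation}
Pointwise, $\varphi^2|\nabla Y|\le z^2|\p_zf_0|+O(\eta)$. So~\eqref{small}
and Hardy's inequality give
\begin{equation}\label{e}
e'\le(R,\rho)-\bigl(\tfrac34-O(\eta)\bigr)|\rho|_V^2+|\nabla v|_\infty|\rho|^2
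-\eta^{-1}(\adv{\rho}\ba,\rho)-(\adv{\rho}\nabla\psi_0,\rho).
\end{equation}
The last two terms oscillate in time. We remove them by two corrections of
the energy. Both involve only finitely many modes of~$\rho$, so they are
absolutely continuous and can be differentiated by means of~\eqref{rho}.

Let $A=A(t,\theta)$ be the symmetric operator $\rho\mapsto\Pi((D\bb)\rho)$,
so that $(A_\theta\rho,\rho)=(\adv{\rho}\ba,\rho)$. Let~$P$ be the spectral
projection of~$L$ for the interval $[0,\eta^{-2}]$, and put $y=PAP\rho$.
For $|\rho|_V\le1$ and all $t,\theta,\eta$, the vectors $A\rho$, $AP\rho$,
and $A_\theta(\rho+P\rho)$ lie in a fixed compact subset of~$H$. The
operators $I-P$, $\eta L^{1/2}P$, and multiplication
by~$e^{-c\varphi/\eta}$ have norm at most~$1$ and tend strongly to zero as
$\eta\to0$. Also, $|(I-P)\rho|\le\eta|\rho|_V$. Therefore
\begin{equation}\label{o1}
|y-A\rho|+\eta|y|_V+|e^{-c\varphi/\eta}y|
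+|(I-P)A_\theta(\rho+P\rho)|=o(1)|\rho|_V ,
\end{equation}
where $o(1)$ does not depend on~$\rho$. By interpolation,
$|y|_{L^3}\le C\eta^{-1/2}|\rho|$. Moreover,
$|\eta Y|+\varphi|\eta\nabla Y|\le Ce^{-c\varphi/\eta}$ pointwise. These
bounds and Hardy's inequality yield
\begin{align*}
\eta^{-1}\bigl((A_\theta\rho,\rho)-(A_\theta P\rho,P\rho)\bigr)
&=\eta^{-1}\bigl(A_\theta(\rho+P\rho),(I-P)\rho\bigr)=o(1)|\rho|_V^2,\\
\eta(\B(U)\rho,y)&=(\B(\ba)\rho,A\rho)+o(1)|\rho|_V^2,\\
\eta(\nabla\rho,\nabla y)&=o(1)|\rho|_V^2,\\
\eta|(\adv{\rho}\rho,y)|&\le\eta|\rho|_{L^6}|\rho|_V|y|_{L^3}
\le C\eta^{1/2}|\rho|\,|\rho|_V^2 .
\end{align*}
Denote by~$\mathcal O$ any quantity whose absolute value is at most
$$
\bigl(o(1)+C\eta^{1/2}|\rho|\bigr)|\rho|_V^2+o(1)|R_1|\,|\rho|+o(1).
$$
By~\eqref{res} and~\eqref{o1}, the terms $(R_2,\rho)$ and $\eta(R,y)$ are
of this type. Hence~\eqref{rho} gives
\begin{equation}\label{c1}
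\frac{\rm d}{{\rm d}t}\,\eta(AP\rho,P\rho)
=\eta^{-1}(\adv{\rho}\ba,\rho)-2(\B(\ba)\rho,A\rho)+\mathcal O .
\end{equation}

We are left with the quadratic form
$q(\rho)=2(\B(\ba)\rho,A\rho)+(\adv{\rho}\nabla\psi_0,\rho)$. Its mean
in~$\theta$ is zero, because the first term is odd and
$\overline{\nabla\psi_0}=0$. It comes from a bilinear form continuous on
$V\times H$, and so it is compact on~$V$. We can thus fix~$N$, independently
of~$\eta$, such that $|q(\rho)-q(\Pi_N\rho)|\le\frac14|\rho|_V^2$ for
all~$t,\theta$. Define a symmetric operator $Z=\Pi_NZ\Pi_N$ by
$(Z_\theta\rho,\rho)=q(\Pi_N\rho)$ and $\overline Z=0$. Since
$|Z\rho|_V\le C|\rho|$ and $|\B(U)\rho|\le C\eta^{-1}|\rho|_V$, we have
\begin{equation}\label{c2}
\frac{\rm d}{{\rm d}t}\,\eta^2(Z\rho,\rho)=q(\Pi_N\rho)+\mathcal O .
\end{equation}

Put $E=e+\eta(AP\rho,P\rho)+\eta^2(Z\rho,\rho)$. This function is
absolutely continuous, and $E(s)=\frac12|\rho(s)|^2$. For small~$\eta$ we
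have $|\rho|^2\le2e\le4E$. Adding~\eqref{e}, \eqref{c1}, and~\eqref{c2},
we get
$$
E'\le-\tfrac12|\rho|_V^2+|\nabla v|_\infty|\rho|^2+|R_1|\,|\rho|+\mathcal O .
$$
As long as $E\le\eta^{-1/2}$, the dissipative term absorbs the first part
of~$\mathcal O$, and
$$
E'\le4|\nabla v|_\infty E+4|R_1|\sqrt E+o(1).
$$
On that time interval, Gronwall's lemma gives
$$
|\rho|\le2\sqrt E\le4\delta\exp\Bigl(2\int_I|\nabla v|_\infty\,{\rm d}r\Bigr)+o(1).
$$
The right-hand side is bounded as $\eta\to0$. So for small~$\eta$ the
continuous function~$E$ never reaches~$\eta^{-1/2}$, and the estimate holds
on all of $[s,t]$. Since $U=v$ at the times~$s$ and~$t$, it remains to
choose~$\eta$ so small that the term $o(1)$ is at most~$\gamma$ for every
$v\in F$. \qed

\end{document}
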